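\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\foc}{\operatorname{foc}}
\newcommand{\ns}{\operatorname{ns}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tw}[1]{{}^#1\!}
\let\phi=\varphi
\let\eps=\varepsilon

\newtheorem{thm}{Theorem}[section]
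\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Linked Height Zero Characters and Nilpotent Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call two irreducible characters of a finite group linked if their reductions
modulo $p$ have a common constituent. For $p\ge7$ we prove that a $p$-block of
an arbitrary finite group is nilpotent as soon as any two linked height zero
characters in it have the same degree. In particular, a block is nilpotent if
and only if its height zero characters are modularly irreducible. For
$p$-solvable groups these results hold for every prime.
\end{abstract}

\maketitle

\section{Introduction}

A nilpotent block, in the sense of Brou\'e and Puig \cite{BP}, has a single
irreducible Brauer character, and each of its height zero characters is a lift
of it. Since the definition of these blocks is local, one would like to know
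whether they can be recognised from this behaviour of their characters.

\smallskip
Malle and Navarro \cite{MN} considered two conditions on the height zero
characters of a block: that they all have the same degree, and that they all
remain irreducible modulo $p$. They conjectured that the first characterises
nilpotent blocks, and pointed out that the second appears to be closely
related. They treated both for principal blocks and for normal or abelian
defect groups. Their main theorem concerns the first condition: a block of a
quasi-simple group which satisfies it has abelian defect groups and is
nilpotent, with two families of possible exceptions. These were removed by
Gramain \cite{Gr} and by Kessar and Malle \cite{KM}.

\smallskip
Here we weaken the hypothesis and allow any finite group. We compare the
degrees of two height zero characters only when they are \emph{linked}, that is,
when they share a modular constituent. Each of the two conditions above implies
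that such degrees are equal. We show that for $p\ge7$ this already forces the
block to be nilpotent (Theorem~\ref{main}). For these primes this contains the
conjecture of Malle and Navarro and also its modular companion, and it answers
a question of Kessar, Linckelmann and Navarro \cite[Remark~1.3]{KLN}. The
result is not a formal consequence of the conjecture: any two characters in a
block are joined by a chain of links, but the chain may pass through characters
of positive height.

\smallskip
The proof uses the classification of finite simple groups. As the decomposition
matrices of these groups are largely unknown, links have to be found
indirectly. We obtain them from a congruence for projective characters
(Section~2), in the spirit of Pahlings' theorem on the principal block
\cite{Pa}; the passage to arbitrary blocks rests on the methods of \cite{KLN}
and \cite{KL}. In Sections~3 and~4 we lift links from a component to the whole
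group, and Sections~5--8 deal with the possible components. The last section
treats groups without components. Its solvable part follows
\cite[Section~10]{MN}, but needs only the case of the large orbit question
raised there which was settled by Dolfi and Navarro \cite{DN}.

\smallskip
We expect the theorem to hold for all primes, but for $p\le5$ we prove it only
for $p$-solvable groups. Our estimates for groups of Lie type fail for these
primes, and many more blocks of sporadic groups would have to be considered.

\section{LEHZD Blocks and Nilpotent Blocks}

Our notation for blocks follows \cite{Na}, and $\cO$ is the valuation ring of a
large enough $p$-modular system. We write $\chi^0$ for the restriction of
$\chi$ to $p$-regular elements, $\Phi_\phi$ for the projective character of
$\phi\in\IBr(G)$, and $\nu_z$ for the $z$-adic valuation. We say that a block is
{\bf LEHZD} if any two linked height zero characters in it have equal degree.

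\begin{thm}\label{main}
 Let $B$ be a $p$-block of a finite group $G$. Assume that $p\ge7$ or that $G$
 is $p$-solvable. Then the following are equivalent:
 \begin{enumerate}
  \item[\rm(a)] $B$ is LEHZD.
  \item[\rm(b)] $\chi^0$ is irreducible for every $\chi\in\Irr_0(B)$.
  \item[\rm(c)] $B$ is nilpotent.
 \end{enumerate}
\end{thm}

\begin{cor}
 Let $p\ge7$, let $B$ be a block algebra of $\cO G$, and let $e$ be the sum of
 the central idempotents of its height zero characters.
 \begin{enumerate}
  \item[\rm(a)] If $G$ is quasi-simple and $B$ is LEHZD, then $B$ is nilpotent
   with abelian defect groups.
  \item[\rm(b)] $Be$ is Morita equivalent to a commutative $\cO$-algebra if and
   only if $B$ is nilpotent.
 \end{enumerate}
\end{cor}

\begin{proof}
Nilpotent blocks of quasi-simple groups have abelian defect groups \cite{AE}.
The condition on $Be$ implies (b) of the theorem, and it holds for nilpotent
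blocks by \cite[Remark~1.3]{KLN}.
\end{proof}

In Theorem~\ref{main}, (c) implies (b) by \cite{BP}, and (b) clearly implies
(a). The rest of the paper shows that (a) implies (c). We use two known facts
repeatedly.
\begin{enumerate}
 \item[(F1)] In a block with abelian defect groups all characters have height
  zero \cite{KM}. Such a block is nilpotent if its characters all have the same
  degree, or are all modularly irreducible (\cite{OT}, \cite[Theorem~4.1]{MN}).
 \item[(F2)] If $B$ covers a $G$-invariant nilpotent block of $N\lhd G$, then
  $B$ is Morita equivalent to a block of a group whose non-abelian composition
  factors are those of $G/N$ \cite{KP}. If $N$ is a $p'$-group, that group is a
  central $p'$-extension of $G/N$. This equivalence, like the Fong--Reynolds
  correspondence, multiplies all degrees by a constant and preserves the fusion
  system. So neither changes whether a block is LEHZD or nilpotent.
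\end{enumerate}

Let $b$ be a block of a group $N$ with defect group $D$ and fusion system $\cF$.
For an ordinary or Brauer character $\theta$ of $b$ put
$\|\theta\|=\theta(1)/|N:D|_p$. The group $\Lambda=\Irr(D/\foc(\cF))$ acts
freely on $\Irr_0(b)$ by the $*$-construction, without changing $\theta^0$
\cite{Ro}. Call $X\subseteq\Irr_0(b)$ \emph{saturated} if membership of $\theta$
in $X$ depends only on $\theta^0$. For such $X$ and
$\Psi=\sum_{\phi\in\IBr(b)}a_\phi\Phi_\phi$ with $a_\phi\in\cO$, we put
$$\sigma(X,\Psi)=\frac1{|\Lambda|}\sum_{\theta\in X}[\Psi,\theta]\,\|\theta\|
  \ \in\cO .$$
Note that $\Lambda=1$ if the sum itself is a unit.

\begin{lem}\label{count}
 Suppose that $b$ is not nilpotent, and let $Q$ be a $p$-group acting on $N$
 and stabilising $b$, $X$ and $\Psi$. Assume that
 \begin{enumerate}
  \item[\rm(i)] $a_\phi$ is a non-unit whenever $p$ divides $\|\phi\|$, or
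  \item[\rm(ii)] $D$ is abelian or $\Lambda=1$.
 \end{enumerate}
 If $\sigma(X,\Psi)$ is a unit, then there are $Q$-invariant characters
 $\theta\in X$, $\theta'\in\Irr_0(b)\setminus X$ and $\phi\in\IBr(b)$ such that
 $a_\phi d_{\theta\phi}d_{\theta'\phi}$ is a unit.
\end{lem}

\begin{proof}
Let $i$ be a source idempotent. There is a unit $u$ with
$\theta(i)\equiv u\|\theta\|$ modulo $J(\cO)$ for all $\theta$
\cite[Section~3]{KLN}. Let $\Delta_\theta$ be the determinant of $D$ on the
source algebra module belonging to $\theta$. Then
$\Delta_{\eta*\theta}=\eta^{\theta(i)}\Delta_\theta$ for $\eta\in\Lambda$
\cite[Proposition~10]{KL}. Moreover $D/D'=\foc(\cF)/D'\times T/D'$ for a
subgroup $T$ determined by $\cF$ \cite[Proposition~2.7]{DGPS}. Hence
$$\cN=\{\theta\in\Irr_0(b)\mid \Delta_\theta\text{ is trivial on }T\}$$
is a transversal for the $\Lambda$-orbits. It is independent of the choice of
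$D$ and $i$, so it is $Q$-stable. We claim that
\begin{equation}\label{cong}
 \sum_{\theta\in\cN}d_{\theta\phi}\|\theta\|\equiv0\pmod p
 \qquad\text{whenever $a_\phi$ is a unit.}
\end{equation}
In case (ii) this follows from (F1) and the fact that $|D|$ divides
$\sum_{\theta\in\Irr(b)}d_{\theta\phi}\|\theta\|$, since $\foc(\cF)\ne1$.

In case (i) the simple module of the source algebra belonging to $\phi$ has
$p'$-dimension, so it restricts to a $D$-stable simple module $U$ of the
hyperfocal subalgebra. The projective cover of $U$ is free over the non-trivial
hyperfocal subgroup. So $p$ divides its rank $\sum_W[\,\overline W:U]\dim W$,
where $W$ runs over the simple modules in characteristic zero. Only the
$D$-stable $W$ of $p'$-dimension contribute modulo $p$. By
\cite[Propositions~2.3 and~2.4]{KLN} each of these is the restriction of
exactly $|\Lambda|$ members $\theta$ of $\Irr_0(b)$, and every member arises in
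this way. As $d_{\theta\phi}=[\,\overline W:U]$, we obtain \eqref{cong}.

Now $\sigma(X,\Psi)=\sum_\phi a_\phi\sum_{\theta\in X\cap\cN}
d_{\theta\phi}\|\theta\|$. Counting $Q$-orbits, we find a $Q$-invariant $\phi$
for which $a_\phi$ and the inner sum are units. By \eqref{cong} the
corresponding sum over $\cN\setminus X$ is a unit too. Counting $Q$-orbits in
these two sums gives $\theta$ and $\theta'$.
\end{proof}

The character $\Psi=\sum_\phi\|\phi\|\Phi_\phi$ always satisfies (i). For it,
$\sigma(X,\Psi)=|\Lambda|^{-1}\sum_{\theta\in X}\|\theta\|^2$, and we call this
number the \emph{mass} of $X$.

\section{Normal Subgroups}

In this section $B$ is an LEHZD block of $G$, $P$ is a Sylow $p$-subgroup of
$G$, and $b$ is a $G$-invariant block of $M\lhd G$ covered by $B$. We assume
that LEHZD blocks of central extensions of subgroups of $G/M$ are nilpotent.

Call $\xi\in\Irr_0(b)$ \emph{extendible} if it extends to $PM$. The obstruction
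to extending $\xi$ to its stabiliser $G_\xi$ then has $p'$-order. So $\xi$ has
an extension $\hat\xi$ to a central extension $\hat G_\xi$ of $G_\xi$ by a
cyclic $p'$-group, in which $M$ is embedded as a normal subgroup. Put
$\Gamma_\xi=\hat G_\xi/M$. The characters of $G$ over $\xi$ are the
$\chi_\gamma=(\hat\xi\gamma)^G$, where $\gamma$ runs over the irreducible
characters of $\Gamma_\xi$ lying over a certain character of the cyclic group.

A $P$-invariant $\phi\in\IBr(b)$ is \emph{visible} in $\xi$ if the restriction
of $\hat\xi^0$ to the stabiliser of $\phi$ has an irreducible constituent
$\rho$ with $\rho_M=m\phi$ and $p\nmid m$. This holds in particular if
$p\nmid d_{\xi\phi}$.

\begin{lem}\label{lift}
 Let $\xi,\xi'\in\Irr_0(b)$ be extendible.
 \begin{enumerate}
  \item[\rm(a)] Some member of $\Irr_0(B)$ lies over $\xi$.
  \item[\rm(b)] If $\chi_\gamma\in\Irr_0(B)$, then $\gamma$ has height zero in
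   a nilpotent block. If moreover $\xi^0$ is irreducible and has the same
   stabiliser as $\xi$, then $\chi_\gamma^0$ is irreducible.
  \item[\rm(c)] If some $\phi$ is visible in both $\xi$ and $\xi'$, then every
   member of $\Irr_0(B)$ over $\xi$ is linked to a member of $\Irr_0(B)$ over
   $\xi'$.
 \end{enumerate}
\end{lem}

\begin{proof}
(a) As a $b$-bimodule, $B$ is a summand of $\bigoplus_{g\in G/M}gb$, and each
$gb$ is indecomposable. So $B$ is a free $b$-module. Its character vanishes on
$PM\setminus M$. For an extension $\tilde\xi$ of $\xi$ to $PM$ this gives
$$\sum_{\chi\in\Irr(B)}\chi(1)[\chi_{PM},\tilde\xi]
  =\frac{\dim B}{\dim b}\cdot\frac{\xi(1)}{|PM:M|}.$$
If $D$ is a defect group of $B$, then $(\dim B)_p=|G|_p|G:D|_p$ by a theorem of
Brauer, and similarly for $b$. So the right-hand side has $p$-part $|G:D|_p$,
and (a) follows.

(b) If $\gamma$ and $\gamma'$ are linked, so are $\chi_\gamma$ and
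$\chi_{\gamma'}$. Hence the whole block $\beta$ of $\gamma$ is mapped into $B$.
Comparing $p$-parts of degrees, we see that $\gamma\in\Irr_0(\beta)$ and that
$\Irr_0(\beta)$ is mapped into $\Irr_0(B)$. So $\beta$ is LEHZD, hence
nilpotent, and $\gamma^0$ is irreducible. The last assertion follows by
Clifford theory of Brauer characters.

(c) Let $\chi=\chi_\gamma\in\Irr_0(B)$ lie over $\xi$, and put $h=\gamma(1)_p$.
Let $\rho,\rho'$ be the constituents showing that $\phi$ is visible in
$\xi,\xi'$. All the stabilisers involved contain $P$. Thus $\chi^0$ contains
$(\rho\gamma^0)^G$, whose degree has $p$-part $h\phi(1)_p$. So $\chi^0$ has a
composition factor $V$ such that the multiplicity of $\phi$ in $V_M$ is
non-zero and has $p$-part at most $h$.

Let $W$ be the $\hat G_{\xi'}$-module induced from $\rho'$. Its Brauer character
is contained in $\hat\xi'^{\,0}$. The dimension of the $\Gamma_{\xi'}$-module
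$\Hom_M(W,V)$ has $p$-part at most $h$, and so the same holds for its component
$U$ in some block $\beta$. A simple submodule $U_0$ of $U$ gives a non-zero map
$W\otimes U_0\to V$. Thus $V$ is a composition factor of $(W\otimes U_0)^G$, and
$\beta$ is mapped into $B$. In particular $h$ divides all degrees in $\beta$.
As $\dim U$ is an integral combination of these degrees, some
$\gamma'\in\Irr(\beta)$ has $\gamma'(1)_p=h$. Then $\chi_{\gamma'}\in\Irr_0(B)$.
By (b), $\beta$ is nilpotent and $\gamma'^{\,0}$ is the Brauer character of
$U_0$. Hence $V$ occurs in $\chi_{\gamma'}^0$.
\end{proof}

\section{Quasi-Simple Groups}\label{sec:qs}

Let $\ns(G)$ be the product of the orders of the non-abelian composition factors
of $G$. It does not increase on passing to subgroups, quotients or central
extensions. From now on $(G,B)$ is a counterexample to Theorem~\ref{main} with
$(\ns(G),|G:Z(G)|,|G|)$ lexicographically minimal. By (F2), every block of a
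normal subgroup covered by $B$ is $G$-invariant, $O_{p'}(G)$ is central, and $B$
covers a faithful character of $O_{p'}(G)$. The following result will occupy us
until the end of Section~\ref{sec:alt}.

\begin{thm}\label{nocomp}
 The group $G$ has no component.
\end{thm}

Suppose that $S$ is a component, and let $b_S$ be its block below $B$. By (F2),
applied to the normal closure of $S$, the block $b_S$ is not nilpotent. So $G$
is not $p$-solvable, and $p\ge7$.

For groups of Lie type we shall want to pass to a group with connected centre.
An \emph{enlargement} of $S$ is a group $\tilde S\unrhd S$, with $\tilde S/S$ an
abelian $p'$-group and $C_{\tilde S}(S)=Z(\tilde S)$, together with an extension
to $\tilde S$ of the action of a group $\cA\le\Aut(S)$. We require that $\cA$
contains the automorphisms induced by $N_G(S)$ and by $\tilde S$, and that the
latter act on $\tilde S$ by conjugation.

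\begin{lem}\label{enlarge}
 For any enlargement $\tilde S$ there is a group $G^\circ$ with
 $\ns(G^\circ)\le\ns(G)$ and an LEHZD block $B^\circ$ of $G^\circ$ with the
 following properties.
 \begin{enumerate}
  \item[\rm(a)] $G^\circ$ has a subgroup
   $N_1\cong\tilde S/O_p(Z(\tilde S))\times E$, with $E$ a cyclic $p'$-group,
   whose conjugates $N_1,\dots,N_n$ form a central product $N$.
  \item[\rm(b)] $B^\circ$ covers an invariant block of $NC_{G^\circ}(N)$. The
   block $b$ of $N_1$ below it comes from a block of $\tilde S$ covering $b_S$,
   and is not nilpotent.
  \item[\rm(c)] The order of $A=N_{G^\circ}(N_1)/N_1C_{G^\circ}(N_1)$ divides
   $|\Out(S)|$, and a Sylow $p$-subgroup $Q$ of $N_{G^\circ}(N_1)$ acts on
   $N_1$ through $\cA$.
 \end{enumerate}
 If $\tilde S=S$ we can take $E=1$, and if also $p\nmid|Z(S)|$ we can take
 $G^\circ=G$.
\end{lem}

\begin{proof}
Let $S^k$ be the external direct product of the conjugates of $S$, and
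$\pi:S^k\to G$ the multiplication map. The action of $G$ on $S^k$ extends to
$\tilde S^k$. Let $Y=\Irr(\tilde S/S)^k$, and let $E$ be the group of
$|\tilde S:S|$-th roots of unity. Let $y\in Y$ act on $\tilde S^k\times E$ by
$(g,z)\mapsto(g,y(g)z)$, and put
$$\hat G=\big((\tilde S^k\times E)\rtimes(Y\rtimes G)\big)\big/
  \{g^{-1}\pi(g)\mid g\in S^k\}.$$
Then $\ns(\hat G)=\ns(G)$ and $Y\times E\lhd\hat G$. If $\eps\in\Irr(E)$ is
faithful, the stabiliser of $1_Y\times\eps$ is $E\times(Y\rtimes G)$. So the
Fong--Reynolds correspondence turns $B$ into a non-nilpotent LEHZD block of
$\hat G$.

Apply this correspondence again to make the covered block of the image
$\tilde N$ of $\tilde S^k\times E$ invariant. By (F2) and minimality, its
factor on $\tilde S\times E$ is not nilpotent. Next factor out
$O_p(Z(\tilde N))$, and take a dominated block whose defect group is the image
of the original one \cite[(9.9)]{Na}. This block is LEHZD. Let $N_1$ be the
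image of $\tilde S\times E$, and $N$ its normal closure. As long as a covered
block of the centraliser of $N$ is not invariant, pass to its stabiliser and
redefine $N$. This process ends with a group satisfying (a) and (b).

An element of $N_{G^\circ}(N_1)$ acts on $N_1$ as a product of elements of
$\Irr(\tilde S/S)$ and $\cA$. Those $y\in\Irr(\tilde S/S)$ which stabilise $b$
fix its central character, so are trivial on $Z(\tilde S)$. Their number thus
divides $|\tilde S:SZ(\tilde S)|$, which is the order of the image of
$\tilde S$ in $\Out(S)$. Hence $|A|$ divides $|\Out(S)|$. Finally, by Sylow's
theorem $Q$ acts through $\cA$ once the identification in (a) is twisted by a
suitable $y$.
\end{proof}

Call $\theta\in\Irr_0(b)$ \emph{admissible} if it extends to
$N^+=QN_1/C_Q(N_1)$. Two admissible characters $\theta,\theta'$ are
\emph{adjacent} if $p\nmid d_{\theta\phi}d_{\theta'\phi}$ for some $Q$-invariant
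$\phi\in\IBr(b)$, or if $p\nmid|A|$ and they are linked. They are
\emph{connected} if they are joined by a chain of adjacent characters. If
$p\nmid|A|$, then $N^+=N_1$ and all of $\Irr_0(b)$ is admissible.

\begin{prop}\label{up}
 Let $\theta$ and $\theta'$ be connected.
 \begin{enumerate}
  \item[\rm(a)] $\theta(1)/\theta'(1)$ is a quotient of two divisors of $|A|$.
  \item[\rm(b)] Suppose that $\theta^0=\phi$ is irreducible and
   $A_\theta=A_\phi$. Then the constituents of $\theta'^{\,0}$ are
   $A$-conjugate to $\phi$ and form one $A_{\theta'}$-orbit. If $A$ is cyclic,
   they occur with multiplicity one.
 \end{enumerate}
\end{prop}

\begin{proof}
Put $C=C_{G^\circ}(N)$ and $G_1=N_{G^\circ}(N_1)$, and let $P$ be a Sylow
$p$-subgroup of $G^\circ$. By minimality, Lemma~\ref{lift} applies to $G^\circ$
with $M=N$ and with $M=NC$. By Sylow's theorem, applied once for each $P$-orbit
on the $N_i$, we can choose $g_i$ with $N_1^{g_i}=N_i$ such that
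$g_ixg_j^{-1}\in Q$ whenever $x\in P$ and $N_i^x=N_j$. For a $Q$-invariant
ordinary or Brauer character $\alpha$ in $b$, let $\alpha^{[n]}$ be the product
of the $\alpha^{g_i}$. This is a $P$-invariant character of $N$. If $\theta$ is
admissible, tensor induction extends $\theta^{[n]}$ to $PN/(P\cap C)$.

As $Z(N)$ is a $p'$-group, $C$ embeds in $PC/(P\cap N)$. A height zero character
of the block of this group covering the block of $C$ restricts to a height zero
character $\eta\in\Irr(C)$. Multiplying the two extensions shows that
$\theta^{[n]}\eta$ extends to $PNC$. Since $\eta$ has height zero, there is a
$P$-invariant $\omega\in\IBr(C)$ with $p\nmid d_{\eta\omega}$.

Suppose that $\psi\in\IBr(b)$ makes $\theta$ adjacent to another character.
Take a lattice $L$ affording $\theta$ and carrying an associated projective
representation of $(G_1)_\theta$. Modulo $J(\cO)$, its restriction to the
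stabiliser of $\psi$ has a composition factor $W$ over $\psi$ with
$\dim W/\psi(1)$ prime to $p$. Indeed, if $p\nmid|A|$ any factor over $\psi$
will do, and otherwise $p\nmid d_{\theta\psi}$. The subquotient $W^{\otimes n}$
of $L^{\otimes n}$ shows that $\psi^{[n]}$ is visible in $\theta^{[n]}$.
Tensoring with such a factor for $\eta$ and $\omega$ shows that
$\psi^{[n]}\omega$ is visible in $\theta^{[n]}\eta$. So by Lemma~\ref{lift} a
chain from $\theta$ to $\theta'$ lifts to a chain of linked characters in
$\Irr_0(B^\circ)$, and these all have the same degree.

For (a) we lift over $NC$. The index $|G^\circ:NC|$ divides $|A|^nn!$, so for
every prime $z$
$$n\,|\nu_z(\theta(1))-\nu_z(\theta'(1))|\le n\nu_z(|A|)+\nu_z(n!)
  <n(\nu_z(|A|)+1).$$

For (b) we lift over $N$. By Lemma~\ref{lift}(b) the first character in the
lifted chain is modularly irreducible, and hence all of them have the same
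reduction. So the constituents of $\theta'^{\,0}$ are conjugate to $\phi$.
Moreover the projective representation of $(G_1)_{\theta'}$ associated with
$\theta'$ is irreducible modulo $J(\cO)$, since a proper submodule would have a
proper invariant tensor power. The remaining claims follow by Clifford's
theorem.
\end{proof}

Call $X\subseteq\Irr_0(b)$ \emph{isolated} if $\theta(1)/\theta'(1)$ is never a
quotient of divisors of $|A|$ for $\theta\in X$ and
$\theta'\in\Irr_0(b)\setminus X$. Such a set is saturated and $Q$-stable.

\begin{cor}\label{crit}
 The following hold.
 \begin{enumerate}
  \item[\rm(a)] If $N^+/N_1$ is cyclic, then no isolated set satisfies the
   hypotheses of Lemma~\ref{count}. In particular none has unit mass.
  \item[\rm(b)] $b_S$ is not the principal block.
  \item[\rm(c)] Let $|A|\le2$, and let $\theta\in\Irr_0(b)$ have irreducible
   reduction $\phi$ with $A_\theta=A_\phi$. Then $p$ divides $\sum\|\theta'\|$,
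   taken over the $\theta'\in\Irr_0(b)$ whose reduction is a sum of distinct
   $A$-conjugates of $\phi$, including $\phi$.
 \end{enumerate}
\end{cor}

\begin{proof}
In (a), $Q$-invariant characters are admissible, so Lemma~\ref{count} would
contradict Proposition~\ref{up}(a). For (b) take $\tilde S=S$. The
$Q$-invariant $p'$-degree characters of the perfect group $N_1$ are admissible
\cite[(8.16)]{Is}. If $b$ were principal, Lemma~\ref{count} with $X=\{1\}$ and
$\Psi=\Phi_1$ would give $\theta'\ne1$ adjacent to $1$. By
Proposition~\ref{up}(b) all $p$-regular elements would lie in the kernel of
$\theta'$, which is absurd. In (c), Proposition~\ref{up}(b) shows that the sum
is congruent modulo $p$ to $\|\Phi_\phi\|$.
\end{proof}

\section{Abelian Defect Groups}

The next argument borrows the integrality idea of Okuyama and Tsushima
\cite{OT}.

\begin{prop}\label{abel}
 Take $\tilde S=S$. Suppose that $p\nmid|Z(S)|$, that $b=b_S$ has abelian defect
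 groups and that $A$ is a $2$-group. Then $A$ is transitive on $\IBr(b)$, and
 $|A|>2$.
\end{prop}

\begin{proof}
By (F1) any two members of $\Irr(b)$ are connected. If $g$ is the least degree
in $b$, then by Proposition~\ref{up}(a) all degrees have the form $2^jg$. So $g$
divides all Brauer degrees, and characters of degree $g$ are modularly
irreducible.

Choose $\phi\in\IBr(b)$ of degree $g$ with $A_\phi$ maximal, and let $T$ be a
$2$-subgroup of $N_G(S)$ mapping onto $A_\phi$. Then $\phi$ extends to a central
extension of $S\rtimes T$ by a $2$-group. The extension is an integral
combination of reductions of characters over $b$. These have degrees of the
form $2^jg$, so one of them has degree $g$. Its restriction $\theta\in\Irr(b)$
satisfies $A_\phi\le A_\theta\le A_{\theta^0}$, and equality holds by
maximality. Hence Proposition~\ref{up}(b) applies to every $\theta'\in\Irr(b)$,
and $A$ is transitive on $\IBr(b)$.

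Now let $|A|\le2$. If $|\IBr(b)|=1$, all characters of $b$ are modularly
irreducible, against (F1). So $|\IBr(b)|=2$, the characters moved by $A$ have
degree $g$, and the fixed ones have degree $2g$. A fixed one, say $\theta'$,
exists because $b$ is a block.

Let $\alpha\in\Aut(S)$ represent the generator of $A$, with $\alpha^2$ equal to
conjugation by $x\in S$. In a representation affording $\theta'$, a matrix
inducing $\alpha$ has square a scalar multiple of the image of $x$, so it
commutes with that image. Since $\theta'$ is faithful, $\alpha(x)=x$. Thus the
cyclic extension $\tilde S=\langle S,\alpha\rangle$ with $\alpha^2=x$ exists,
and it is an enlargement. All its characters over $b$ have degree $2g$. By (F1)
this contradicts Lemma~\ref{enlarge}(b).
\end{proof}

\section{Unipotent Blocks}\label{sec:unip}

Let $S$ be of Lie type in characteristic $r\ne p$, and put
$\tau=\nu_r(|\Out(S)|)$. Let $H=H(q)$, with $q=r^f$, be a simple factor of the
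centraliser of a semisimple element in the dual group. If $H$ is a Suzuki or
Ree group, then $f$ is a half-integer and $\tau=\nu_r(2f)$. Otherwise
$\tau\le\nu_r(6f)$. Hence
\begin{equation}\label{tau}
 2f>\tau,\qquad\text{and}\qquad f>\tau\ \text{ if $q>4$ is an integer.}
\end{equation}
For a character $\chi$ put $\nu(\chi)=\nu_r(\chi(1))$. If $\chi$ is unipotent,
let $a(\chi)$, $A(\chi)$ and $n_\chi$ be the valuation, the degree and the
denominator of its degree polynomial $\Deg\chi$. So
$\nu(\chi)=fa(\chi)-\nu_r(n_\chi)$. We write $N_H$ for the number of positive
roots.

Let $e$ be the order of $q$ modulo $p$, with the conventions of \cite{BMM} for
Suzuki and Ree groups. The unipotent characters in a unipotent block of $H$
form an $e$-Harish-Chandra series $\cE=\cE(H,(L,\lambda))$. We assume $L\ne H$.
The remaining characters of the block are labelled by $p$-elements $t$ of the
dual group and unipotent characters $\psi$ of their centralisers, where $\psi$
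lies in the series given by $(L,\lambda)$ up to a central torus \cite{CE94}.
Let $\cE^+$ be the set of these $\psi$ for non-central $t$.

By \cite[Theorem~7.3 and the proof of Theorem~7.6]{MN}, the members of $\cE$
labelled by linear characters of the relative Weyl group have height zero, and
the quotient of two of their degrees is $\pm1$ modulo $p$.

\begin{prop}\label{top}
 Suppose that $H$ is classical, or $e\le2$, or $\St\in\cE$. Then there is a set
 $\cT\subseteq\cE$ of one or two characters, labelled by linear characters of
 the relative Weyl group, such that $\nu$ is constant on $\cT$ and
 $\nu(\psi)<\nu(\cT)-\tau$ for all $\psi\in(\cE\setminus\cT)\cup\cE^+$.
\end{prop}

\begin{proof}
If $\St\in\cE$, take $\cT=\{\St\}$. Let $l$ be the rank of $H$. Any other
unipotent character of $H$, or of a proper Levi subgroup, has $a\le N_H-l$. If
$l=1$, then $p\mid q^2-1$ and $q\ge8$. So \eqref{tau} gives the claim.

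Now let $\St\notin\cE$. In a classical group the centraliser of $t$ is, up to
isogeny, a product of a smaller classical group and of groups
$\GL_{m_i}(\pm q^{e'p^{j_i}})$, with $e'$ as defined below. Replace each of the
latter by $\GL_{m_ip^{j_i}}(\pm q^{e'})$ with its Steinberg character. This does
not decrease $\nu$. In an exceptional group $p$ does not divide the order of
the relative Weyl group, and the centralisers that occur are $e$-split. So
instead of $\cE^+$ it suffices to consider the series of $(L,\lambda)$ in proper
$e$-split Levi subgroups.

Let $e=1$. By Howlett--Lehrer theory the degrees in $\cE$ are
$|H:L|_{r'}\lambda(1)/s(q)$, where $s$ runs over the Schur elements of an
Iwahori--Hecke algebra whose parameters are positive powers of $q$
\cite[13.2]{Ca}. These are Laurent polynomials with integer coefficients. For
the sign character the lowest term is $q^{-k}$, where $k$ is the weighted length
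of the longest element. All other Schur elements, including those of proper
parabolic subalgebras, have larger valuation. So the sign character gives a gap
of at least $f$, which suffices as $q\ge8$. (For Suzuki and Ree groups the only
series without $\St$ are those of $\tw2F_4$ above $\tw2B_2$, with $e=1$, and
there the gap is more than $2f$.) The case $e=2$ follows by Ennola duality
\cite{BMM}.

Finally let $H$ be classical and $e\ge3$. We regard $\beta$-sets of partitions
and symbols as arrays with $\kappa=1$ and $\kappa=2$ rows, respectively. Then
$\cE$ consists of the arrays obtained from a core $\Sigma_0$ by adding $w\ge1$
hooks, or cohooks, of length $e'$. Here $e'$ is the order modulo $p$ of $q$,
$-q$ or $q^2$ for linear, unitary and the other groups. So $e'\ge2$, and
$e'\ge3$ if $\kappa=1$ or $q=2$. Let $N_j(\Sigma)$ be the number of entries of
$\Sigma$ which are at least $j$. By \cite[13.8]{Ca},
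$$\nu(\Sigma)=fa(\Sigma)-\nu_r(2)c(\Sigma),\qquad
  a(\Sigma)=\sum_{j\ge1}\binom{N_j(\Sigma)}2+\text{const}.$$
Here $c=0$ for $\kappa=1$. For $\kappa=2$ we have
$c=\max(0,\lfloor(s-1)/2\rfloor)$, where $s$ counts the entries occurring in
one row only.

Put $W=we'$. Let $h$ be the least non-negative integer not occurring $\kappa$
times in $\Sigma_0$; after a shift, $h>W$. Put $N=N_h(\Sigma_0)$. Any
$\Sigma\in\cE$ arises from $\Sigma_0$ by moving $\delta\ge1$ entries $u_i$ to
vacant positions $v_i\ge h$, where the $l_i=v_i-u_i$ are positive multiples of
$e'$ with sum $W$. Put $d_i=\max(h-u_i,0)\le l_i$. Since
$N_j(\Sigma_0)=N+\kappa(h-j)$ for $j\le h$, and $N_j(\Sigma_0)\le N$ for $j>h$,
\begin{equation}\label{aval}
 a(\Sigma)-a(\Sigma_0)\le WN+\kappa\sum_i\binom{d_i}2+\sum_{i<j}\min(l_i,l_j).
\end{equation}
Let $\cT$ consist of the one or two arrays with $\delta=1$ and $v_1=h$. They
have the same entries, and for them both sides of \eqref{aval} equal
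$WN+\kappa\binom W2$. A move changes $c$ by at most one, and does not decrease
it if $u_i<h$. For another character, let $\Delta a$ and $\Delta c$ be the
amounts by which its $a$ and $c$ fall short of those of $\cT$.
\begin{itemize}
 \item If $\delta\ge2$, then $\Delta a\ge\binom\delta2(\kappa e'^2-e')$ and
  $\Delta c\le\delta+1$.
 \item If $\delta=1$ and $u_1<h<v_1$, then $\Delta a\ge\kappa(e'-1)$ and
  $\Delta c\le1$.
 \item If $\delta=1$ and $u_1\ge h$, then $N_j(\Sigma_0)<N$ for $j>u_1$. So
  $\Delta a\ge\kappa(e'-1)+e'$ and $\Delta c\le2$.
 \item A character of a proper $e$-split Levi subgroup consists of an array of
  weight $w-m$, with $m\ge1$, and of characters of linear or unitary groups
  which contribute at most $e'\binom m2$ to $a$. By the previous cases, $\nu$ is
  largest when the array lies in the set $\cT$ for weight $w-m$. Then
  $\Delta a\ge\kappa\binom{me'}2-e'\binom m2\ge\kappa(e'-1)$ and $\Delta c\le1$.
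\end{itemize}
In all cases $\Delta a\ge2$, so \eqref{tau} suffices unless $r=\kappa=2$. Then
the gap $f\Delta a-\Delta c$ is at least $\min(6f-3,\,2f(e'-1)-1)$. As $e'\ge3$
when $f=1$, this exceeds $\nu_2(f)+1\ge\tau$.
\end{proof}

\begin{prop}\label{exc}
 Suppose that $H$ is exceptional, $e\ge3$ and $\St\notin\cE$. Then $a$ is not
 constant on $\cE$. Unless $H$ is $F_4(q)$ or $E_8(q)$ with $q\in\{2,4\}$, we
 have $\nu(\psi)<\max_{\chi\in\cE}\nu(\chi)-\tau$ for all $\psi\in\cE^+$.
\end{prop}

\begin{proof}
Let $\psi$ lie in the series of $(L,\lambda)$ in a proper $e$-split Levi
subgroup $M$. Let $W_M<W_H$ be the Weyl groups and $\cF$ the family of $\psi$.
Let $\cF^-$ be the family of $W_H$ obtained from $\cF$ by truncated induction,
and $\cF^+$ the one obtained by tensoring with the sign character before and
after truncated induction. Then
$$a(\cF^-)=a(\psi),\qquad A(\cF^+)=A(\psi)+N_H-N_M.$$
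For $E\in\cF$, all constituents of $\Ind E$ lie between $\cF^-$ and $\cF^+$ in
Lusztig's order, along which $a$ and $A$ are strictly monotonic \cite{Ge}.

The sum of all reflections acts on the members of a family by the scalar
$N_H-a-A$. It does not act as a scalar on $\Ind E$, because the reflections
outside the parabolic subgroup $W_M$ lie in distinct cosets of it. Hence
$\cF^+\ne\cF^-$, and $k=a(\cF^+)-a(\psi)$ is positive.

The polynomial $\Deg R_M^H(\psi)$ has degree $A(\cF^+)$, and depends only on the
uniform projection of $R_M^H(\psi)$. So $R_M^H(\psi)$ has a constituent
$\chi\in\cE$ in the family $\cF^+$. The polynomial has valuation $a(\psi)$, so
$a$ is not constant on $\cE$. The quotient $\rho=\Deg R_M^H(\psi)/\Deg\chi$ is a
constant times $x^{-k}$ times a quotient of products of cyclotomic polynomials
of total degree $k$. Thus $\rho(x^{-1})=\pm x^k\rho(x)$. At a primitive $e$-th
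root of unity $\rho$ takes a non-zero rational value, by
\cite[Theorem~7.3]{MN}. Hence $e\mid2k$. So $k\ge2$, and $k\ge3$ if $q=2$, as
then $e\ne4$.

Now $\nu(\chi)-\nu(\psi)\ge fk-\nu_r(n_\chi)$, where $n_\chi$ divides $120$,
$24$ and $2$ for $E_8$, $F_4$ and $\tw3D_4$, and divides $6$ otherwise. For odd
$r$ we get $\nu_r(n_\chi)+\tau\le\nu_r(f)+1<fk$. For $r=2$ and
$H\ne F_4,E_8$ we get $\nu_2(n_\chi)+\tau\le\nu_2(f)+2<fk$. For $F_4$ and $E_8$
the bound is $\nu_2(f)+4$, which is less than $2f$ when $f\ge3$.
\end{proof}

\section{Blocks of Groups of Lie Type}

Suppose that $S=\bG^F/Z_0$, with $\bG$ simple and simply connected. Choose a
regular embedding $\bG\le\tilde\bG$ such that $\Aut(\bG^F)$ acts on
$\tilde\bG^F$ \cite[Section~2]{MS}, with $\tilde\bG=\GL_n$ in type $A$. Put
$\tilde G=\tilde\bG^F/Z_0$, and let $\tilde S/S$ be the Hall $p'$-subgroup of
$\tilde G/S$. This is an enlargement. We ignore the direct factor $E$ of $N_1$.
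As $p\ge7$, the group $Q$ acts on $\tilde G$, modulo inner automorphisms, as a
cyclic group of field automorphisms.

\begin{prop}\label{cross}
 The defining characteristic of $S$ cannot be different from $p$.
\end{prop}

\begin{proof}
Suppose that it is. The group $\bar G=\tilde G/O_p(Z(\tilde G))$ contains $N_1$
with $p$-power index. Let $\bar b$ be its block covering $b$, which is not
nilpotent, and let $\tilde b$ be the corresponding block of $\tilde\bG^F$. Then
$\tilde b$ belongs to a semisimple $p'$-element $s$ of the dual group, with
connected centraliser $\bC$.

We use the description of $\tilde b$ by Cabanes and Enguehard (\cite{CE99},
\cite{En}; see also \cite{KM2}, and \cite{Ma} for $\tw2F_4$). There is a
unipotent $e$-Harish-Chandra series of $\bC^F$ such that, under Jordan
decomposition, $\Irr(\tilde b)$ corresponds to the pairs $(t,\psi)$ attached to
this series as in Section~\ref{sec:unip}. The degree of $(t,\psi)$ is
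$|\tilde\bG^{*F}:C_\bC(t)^F|_{r'}\psi(1)$. The characters with $t=1$ form a basic
set \cite{GH}, so include one of height zero. For central $t$, the characters
$(t,\psi)$ and $(1,\psi)$ have the same reduction.

Characters with $t=1$ are fixed by no non-trivial linear character of $p$-power
order, so they restrict irreducibly to $N_1$. Hence $b$ is $\bar G$-invariant.
The ordinary and Brauer characters of height zero in $\bar b$ therefore restrict
irreducibly to $N_1$, with the same decomposition numbers. The $Q$-invariant
ordinary ones restrict to admissible characters, since $Q$ induces a cyclic
group of outer automorphisms of $\bar G$.

Let $\Lambda_\bC$ be the group of $p$-elements of
$Z(\bC)^F\cap[\tilde\bG^*,\tilde\bG^*]$. These are the central $t$ which give
characters of $\bar G$. We claim that the group $\Lambda$ of $\bar b$ satisfies
\begin{equation}\label{lam}
 |\Lambda|\ge|\Lambda_\bC|.
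\end{equation}
The order of $Z(\bC)/Z^\circ(\bC)$ is prime to $p$. Let $\bL\le\tilde\bG$ be a
Levi subgroup dual to the centraliser of $Z^\circ(\bC)$. By
\cite[Theorem~7.7]{BDR}, $\tilde b$ has the same defect group $D$ and fusion
system as a block of $\bL^F$ belonging to $s$. Each $t\in\Lambda_\bC$ gives a
linear character of $\bL^F$ which is trivial on $O_p(Z(\tilde\bG^F))$, and its
restriction to $D$ lies in $\Lambda$. If this restriction is trivial, the linear
character fixes every character of the block, and so $t=1$. This proves
\eqref{lam}.

Suppose first that Proposition~\ref{top} applies to every simple factor of
$\bC^F$ in which the series is not $e$-cuspidal. Let $X$ consist of the
$(t,\psi)$ with $t\in\Lambda_\bC$ and with $\psi$ in the set $\cT$ on each such
factor. These have height zero, and every other character of $\bar b$ has $\nu$
smaller by more than $\tau$. The mass of $X$ is $|\Lambda_\bC|/|\Lambda|$ times a
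number congruent modulo $p$ to a power of $2$ times a unit. As the mass lies in
$\cO$, it is a unit by \eqref{lam}. Lemma~\ref{count} now gives two characters
of $\bar G$ whose restrictions to $N_1$ are adjacent and contradict
Proposition~\ref{up}(a).

Otherwise some factor $H$ is as in Proposition~\ref{exc}. Then $S$ is
exceptional with abelian Sylow $p$-subgroups, and $\bar G=N_1$. In the four
cases excluded there, $S=H=\tilde S$ and $A$ is a $2$-group. By
Proposition~\ref{abel}, $A$ is transitive on $\IBr(b)$, and hence also on the
basic set $\cE$. This is impossible, as $a$ is not constant on $\cE$.

In the remaining cases choose $\theta_0=(1,\psi)$ with $\nu(\psi)$ maximal.
Jordan decomposition is equivariant \cite[Theorem~3.1]{CS}, unipotent characters
are fixed by field and diagonal automorphisms, and $\bC^F$ has fewer than $p$
simple factors. So $\theta_0$ is $Q$-invariant. Let $X$ be the set of
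characters having the same reduction as a character connected to $\theta_0$. By
Propositions~\ref{up}(a), \ref{top} and~\ref{exc}, all members of $X$ have
central $t$. Let $\Psi$ be the virtual projective character with
$[\Psi,\theta_0]=1$ which is orthogonal to the rest of the basic set. Then
$\sigma(X,\Psi)=\|\theta_0\|\,|\Lambda_\bC|/|\Lambda|$ is a unit. By
Lemma~\ref{count} a character outside $X$ is connected to $\theta_0$, which is
absurd.
\end{proof}

\begin{prop}\label{defchar}
 The defining characteristic of $S$ cannot be $p$.
\end{prop}

\begin{proof}
Suppose that $\bG$ is defined over the field with $q=p^f$ elements. By
\cite{Hu}, $\Irr_0(b)$ consists of all $p'$-degree characters over some
$\lambda\in\Irr(Z(\tilde\bG^F))$. These are the semisimple characters
$\theta_s$ with $s$ in a fixed coset $K$ of $[\tilde\bG^*,\tilde\bG^*]^F$, and
$\theta_s(1)=|\tilde\bG^{*F}:C(s)|_{p'}\equiv\pm1\pmod p$. By
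Corollary~\ref{crit}(b), $\lambda$ is non-trivial on $Z(\bG^F)$. So the type is
classical, $E_6$, $\tw2E_6$ or $E_7$. We shall contradict
Corollary~\ref{crit}(a).

In type $A_1$ the degrees are $q\pm1$, and $|\Out(S)|=2f<(q+1)/2$. So the
$(q+1)/2$ characters of degree $q-1$ form an isolated set of unit mass.

Next let the type be $B$, $C$, $D$ or $\tw2D$, with $p\mid f$. Then $|A|$
divides $24f<q-1$. Consider the largest cyclotomic factor in a quotient of two
degree polynomials. By Zsigmondy's theorem, the value at $q$ is a quotient of
divisors of $|A|$ only if the polynomials are equal. So the sets $X_\pm$ of
those $\theta_s$ for which $C(s)$ is a torus $T$ of sign $\eps_T=\pm1$ are
isolated. Now sum over the classes $s$ in $K$ the average of $\eps_T$ over the
Weyl group of $C(s)$. This average is zero unless $s$ is regular. Counting
pairs $(T,s)$ with $s\in T$ in two ways, we get
$$|X_+|-|X_-|=\frac1{|W|}\sum_{w\in W}\eps_{T_w}|T_w\cap K|=\pm1.$$
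The last equality holds because $|T_w\cap K|$ is the value at $q$ of the
characteristic polynomial of the twisted element $w$ on the reflection
representation, and the sign character occurs only in the top exterior power.
So one of $X_\pm$ has unit mass.

In all other cases we choose a maximal torus $T$ of $\tilde\bG^F$ and an integer
$e\ge3$ as follows.
\begin{itemize}
 \item For $\GL_n(\pm q)$, take cycle type $(n)$ if $p\nmid n$ and $(n-1,1)$
  otherwise. Choose $e$ such that $q$ has order $e$ exactly when $\pm q$ has
  order the length of the long cycle.
 \item For $B_n$, $C_n$ and $\tw2D_n$, take a negative $n$-cycle and $e=2n$.
 \item For $D_n$, take negative cycles of lengths $n-1$ and $1$, and $e=2n-2$.
 \item For $E_6$, $\tw2E_6$ and $E_7$, take $e=9$, $18$ and $18$, and the torus
  whose order polynomial is divisible by the $e$-th cyclotomic polynomial.
\end{itemize}
If $q$ has order $e$ modulo a prime $z$, then $T$ contains a cyclic Sylow
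$z$-subgroup of $\bG^F$ whose non-trivial elements are regular, and the same
holds in the dual group. Let $X$ consist of the characters $\pm R_T(\vartheta)$
with $\vartheta\in\Irr(T|\lambda)$ in general position.

We show that $X$ is isolated. A primitive prime divisor $z$ of $p^{fe}-1$ does
not divide $|\Out(S)|$. If $z\nmid\theta_s(1)$, then $s$ is conjugate into the
dual torus $T^*$. If such an $s$ is not regular, the roots of $C(s)$ lie in
$F$-orbits of length divisible by $e$. So there are at least two positive
roots, and $|C(s):T^*|_{p'}\ge(q-1)^2>|\Out(S)|$, as required.

Write $q=q_0^m$ with $m=f_p$. By our choices $m$ is prime to $e$. So a
primitive prime divisor of $q_0^e-1$ is also one of $q^e-1$, and we can choose
$x\in T$ of this prime order whose class is $Q$-stable. Let $n_1$ and $n_0$ be
the numbers of $\vartheta\in\Irr(T|\lambda)$ which are, and are not, in general
position. Their sum divides $|T|$, so one of them is prime to $p$. If $n_1$ is,
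then $X$ has unit mass. Otherwise take $\Psi=\sum_\phi\phi(x)\Phi_\phi$. The
$\vartheta$ not in general position are trivial on $x$, and the sum of all
$\vartheta(x)$ is zero. Hence
$$\sum_{\theta\in X}[\Psi,\theta]\theta(1)=\sum_{\theta\in X}\theta(x)\theta(1)
  =\pm|\tilde\bG^F:T|_{p'}\,n_0$$
is a unit.
\end{proof}

\section{Alternating and Sporadic Groups}\label{sec:alt}

Throughout this section $\tilde S=S$. We refer to \cite{JK} and \cite{Ol} for
the blocks of the symmetric groups and their covers.

\begin{prop}\label{alt}
 The component $S$ is neither $\fA_n$ nor $2.\fA_n$.
\end{prop}

\begin{proof}
Otherwise $n\ge7$ and $|A|\le2$. Let $b$ have core, or bar core, $\gamma$ and
weight $w$. By Proposition~\ref{abel}, $w\ge p$. Let $\lambda=\lambda(\gamma)$
be obtained by adding $wp$ to the first part of $\gamma$. It labels characters
of height zero.

Let $S=\fA_n$. Replacing $\gamma$ by its conjugate $\gamma'$ if necessary, we
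may assume $\gamma_1\ge\gamma_1'$. As $\lambda$ is the most dominant partition
in its block, $\chi^\lambda$ is modularly irreducible. Its reduction is not
fixed by the sign character. Otherwise $\gamma=\gamma'$, so $\lambda$ has
positive content sum and $\chi^\lambda$ does not vanish on transpositions. Hence
$\theta=\chi^\lambda_S$ has an irreducible $\fS_n$-invariant reduction $\phi$.

The central character of $\chi^\mu$ on $3$-cycles is, up to an additive constant,
the sum of the squares of the contents of $\mu$. When $\mu$ is built from
$\gamma$, the contents of the $j$-th rim hook form an interval of length $p$ in
$[1-\gamma'_1-jp,\ \gamma_1+jp-1]$. So in the block this sum is maximal only for
$\lambda$ and possibly for the partition obtained by lengthening the first
column. Thus $\phi$ has one or two lifts, against Corollary~\ref{crit}(c).

Now let $b$ be a spin block. If $\gamma$ is empty, $\lambda$ labels the one or
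two basic spin characters. All other spin characters have more than twice their
degree \cite{KT}, and this contradicts Corollary~\ref{crit}(a).

For non-empty $\gamma$ we show by induction that $\lambda(\gamma)$ is
homogeneous, that is, the reduction of the corresponding supermodule has only
one composition factor up to isomorphism. For $\gamma=(1)$ it is the basic spin
module. By the branching rules of Brundan and Kleshchev (see
\cite[Section~2]{FM}), adding all addable $i$-nodes to a homogeneous strict
partition gives a homogeneous one. Recall that columns $c$ and $c'$ have the
same residue if and only if $c\equiv c'$ or $c+c'\equiv1\pmod p$.

Let $\gamma\ne(1)$, let $\gamma_1,\dots,\gamma_t$ be its longest initial run of
consecutive parts, and let $i$ be the residue of column $\gamma_t$. Removing all
removable $i$-nodes gives a smaller non-empty bar core $\beta$, from which
$\gamma$ is recovered by adding all addable $i$-nodes \cite{Ke}. No part of a bar
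core, and no sum of two parts, is divisible by $p$. It follows that column
$\beta_1$ does not have residue $i$. Indeed, for $t\ge2$ we have
$\beta_1=\gamma_1$, with $\gamma_1\not\equiv\gamma_t$ and
$\gamma_1+\gamma_t-1=\gamma_2+\gamma_t\not\equiv0$, while for $t=1$ all $i$-nodes
at the end of the first row are removed. Lengthening the first row of $\beta$
therefore creates no new addable $i$-node in the second row. So adding all
addable $i$-nodes to $\lambda(\beta)$ gives $\lambda(\gamma)$, and the induction
is complete.

No part of $\lambda$ is divisible by $p$. By the regularisation theorem
(\cite[Theorem~1.2]{BK}, see \cite[Section~3]{FM}), the reduction is then an
irreducible supermodule of the same type. So a character $\theta$ of $S$
labelled by $\lambda$ has irreducible reduction $\phi$, with $A_\theta=A_\phi$.
On the elements of order $3$ above $3$-cycles, the central character for $\mu$
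is a non-constant affine function of $\sum\mu_i^3$. This sum is maximal only for
$\lambda$, which dominates every partition in the block. So the sum in
Corollary~\ref{crit}(c) is just $\|\theta\|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nocomp}]
By Propositions~\ref{cross}, \ref{defchar} and~\ref{alt}, either $S/Z(S)$ is
sporadic or the Tits group, or $S$ is an exceptional covering group. We use the
information in \cite{Atl}. The group $Z(S)$ is a cyclic $p'$-group centralised
by $A$. This implies $|A|\le2$, except that for $S/Z(S)=L_3(4)$ or $U_4(3)$ we
only get that $A$ is a $2$-group.

In these two cases $p=7$, the Sylow subgroups have order $7$, and $|\IBr(b)|$
divides $3$. By Proposition~\ref{abel} it is $1$, so the cyclic block $b$ is
nilpotent, which is false.

Thus $|A|\le2$, and by Proposition~\ref{abel} a defect group $D$ of $b$ is
non-abelian. So $S/Z(S)$ is one of $He$, $O'N$, $Fi_{24}'$ with $p=7$, or $J_4$
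with $p=11$, or the Monster with $p=7$ or $13$. Let $x\in Z(D)\cap D'$ have order
$p$. In each case the centraliser of $x$ in the simple group has a
self-centralising extraspecial normal $p$-subgroup. If $Z(S)=1$, then $b$ is
principal by the third main theorem, against Corollary~\ref{crit}(b).

This leaves $3.O'N$ and $3.Fi_{24}'$. There $A=1$, and $b$ is the only block of
maximal defect over its central character. It contains exactly two characters
of degree $342$, respectively one of degree $783$. This contradicts
Corollary~\ref{crit}(a).
\end{proof}

\section{$p$-Constrained Groups}

We need one more lemma on degrees.

\begin{lem}\label{square}
 Let $X$ be a solvable group with normal subgroups $Z\le K$, such that $K/Z$ is
 a $p'$-group and $X/K$ is a $p$-group. Let $\lambda\in\Irr(Z)$ be
 $X$-invariant. Then there is an $X$-invariant $\theta\in\Irr(K|\lambda)$ such
 that $(\theta(1)/\lambda(1))^2$ divides $|K:Z|$.
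\end{lem}

\begin{proof}
We use induction on $|K:Z|$. Let $M/Z\le K/Z$ be a chief factor of $X$, a
$z$-group say. By \cite[(13.31)]{Is} some $\psi\in\Irr(M|\lambda)$ is invariant
under a Hall $z'$-subgroup of $X$. Then $X=KX_\psi$, and
$|K:K_\psi|(\psi(1)/\lambda(1))^2$ is a power of $z$ not exceeding $|M:Z|$. So it
divides $|M:Z|$. Apply induction to $M\le K_\psi\le X_\psi$ and $\psi$, and
induce the resulting character to $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(G,B)$ be the minimal counterexample of Section~\ref{sec:qs}. Put
$V=O_p(G)$ and $Z=O_{p'}(G)$, let $B$ cover $\lambda\in\Irr(Z)$, and let $P$ be
a Sylow $p$-subgroup. By Theorem~\ref{nocomp}, $C_G(V)\le VZ$. So $B$ is the
only block over $\lambda$, and $\Irr_0(B)$ consists of the characters of
$p'$-degree over $\lambda$. As $B$ is not nilpotent, $G\ne VZ$, and hence
$Z(G)<VZ$. So the theorem holds for central extensions of subgroups of $G/VZ$.
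Bars denote images in $G/V$.

\smallskip\noindent
\emph{Step 1: every $\chi\in\Irr_0(B)$ is modularly irreducible.}
Let $\mu$ be the restriction to $V$ of a linear character of $P$. It has an
extension $\hat\mu$ of $p$-power order to $G_\mu$. As in Lemma~\ref{lift}(b), the
map $\gamma\mapsto(\hat\mu\gamma)^G$ shows that all blocks of $\bar G_\mu$ of
maximal defect over $\lambda$ are nilpotent. Now $\chi^0$ has a constituent of
$p'$-degree. By the case $\mu=1$ it lifts to a character of $\bar G$. This lift
is linked to $\chi$, so has degree $\chi(1)$.

\smallskip\noindent
\emph{Step 2: $N_G(P)=P\times Z$.}
Let $C$ be a $p$-complement in the preimage of $C_{\bar G}(\bar P)$, and put
$\bar N=N_{\bar G}(\bar P)$. Let $\mu$ be as in Step~1 and
$\eps\in\Irr(C_\mu|\lambda)$. We claim that $\eps^C$ is irreducible.

The character $\eps$ determines a block of $\bar G_\mu$ of maximal defect. It
is nilpotent, so its simple module $U$ has $p'$-dimension and the stabiliser of
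$\eps$ in $\bar N_\mu$ is $\bar P\times\bar C_\mu$. Hence the Green correspondent
$U'$ of $U$ is induced from a module $U_0\otimes\eps$ of
$\bar P\times\bar C_\mu$. By Step~1, $U^{\bar G}$ is simple. So $(U')^{\bar G}$
has exactly one summand with vertex $\bar P$. Every indecomposable summand of
$(U')^{\bar N}=(U_0\otimes\eps^C)^{\bar N}$ has vertex $\bar P$, and gives rise
to one such summand. So this module is indecomposable, and the claim follows.

Since $C$ centralises $P/V$, coprime action shows that a linear character of
$P$ has the same stabiliser in $C$ as its restriction to $V$. By the claim, all
characters of $PC/P'$ over $\lambda$ are therefore modularly irreducible. As
$C_G(V)\le VZ$, the group $C/Z$ acts faithfully on $P/P'$. So these characters
form a single block with inertial quotient $C/Z$, and (F1) gives $C=Z$. The
block of $\bar G$ of maximal defect over $\lambda$ now has inertial quotient
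$N_G(P)/PZ$. It is nilpotent, so this quotient is trivial.

\smallskip\noindent
\emph{Step 3: $G$ is solvable.}
For $p\ge7$ this follows from Step~2 and \cite[Theorem~1.1]{GMN}. If $G$ is
$p$-solvable, $P$ acts coprimely and without non-trivial fixed points on every
$p'$-chief factor of $G/Z$. By a well-known consequence of the classification,
these factors are solvable.

\smallskip\noindent
\emph{Step 4: a divisibility.}
Let $K/VZ=O_{p'}(G/VZ)\ne1$, and write $K=V\rtimes K_1$. We may assume
$P=VP_1$ with $P_1=N_P(K_1)$. By Step~2, $C_{K_1}(P_1)=Z$. So by the Glauberman
correspondence each $P_1$-invariant subgroup of $K_1$ containing $Z$ has a
unique $P_1$-invariant irreducible character over $\lambda$. Let $\theta$ be
that of $K_1$. The group $K_1/Z$ acts faithfully on
$W=\Irr(V/\Phi(V)C_V(K_1))$. We claim that
\begin{equation}\label{div}
 |K_1:(K_1)_\mu|\ \text{ divides }\ \theta(1)\qquad
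 \text{for all }\mu\in C_W(P_1).
\end{equation}
Let $\theta_\mu$ be the invariant character of $(K_1)_\mu$. Extend $\mu$ to
$V(K_1)_\mu P_1$, trivially on $(K_1)_\mu P_1$. Multiply by an extension of
$\theta_\mu$ with $V$ in its kernel, and induce to $PK$. The result $\hat\rho$
has $p'$-degree and restricts to some $\rho\in\Irr(K)$.

By Lemma~\ref{lift}, with $M=K$, a central $p'$-extension of $G_\rho/K$ has a
nilpotent block. But $G_\rho/K$ contains the self-centralising normal subgroup
$O_p(G/K)$. The definition of a nilpotent block, applied to this subgroup, shows
that $G_\rho=PK$. Thus $\hat\rho^G\in\Irr_0(B)$, and by Step~1 $\hat\rho^0$ is
irreducible. Having $p'$-degree, it restricts irreducibly to $K$, and so to
$K_1$. This restriction is $\theta_\mu^{K_1}$, which is therefore equal to
$\theta$. This proves \eqref{div}.

\smallskip\noindent
\emph{Step 5: the contradiction.}
Let $z$ be a prime dividing $|K_1:Z|$. Since $P_1$ has no non-trivial fixed
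points on $K_1/Z$, this group has a unique $P_1$-invariant Sylow $z$-subgroup
$L$, and $L$ contains every $P_1$-invariant $z$-subgroup. So
$|K_1:(K_1)_\mu|_z=|L:L_\mu|$ for all $\mu\in C_W(P_1)$. By coprime action $L$ is
faithful on the socle of the $LP_1$-module $W$.

The theorem of Dolfi and Navarro \cite{DN} concerns a group with a nilpotent
normal $p$-complement $L\ne1$, acting faithfully and completely reducibly on a
finite module in characteristic $p$. It provides a vector $\mu$, fixed by a
Sylow $p$-subgroup, with $|L:L_\mu|^2>|L|$. We apply it to the action of $LP_1$
on the socle of $W$. By \eqref{div} we get $\theta(1)_z^2>|K_1:Z|_z$. This
contradicts Lemma~\ref{square} for $X=K_1P_1$.
\end{proof}

\begin{thebibliography}{DGPS}

\bibitem[AE]{AE} J. An, C. W. Eaton, Nilpotent blocks of quasisimple groups for
odd primes. J. Reine Angew. Math. 656 (2011).

\bibitem[Atl]{Atl} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker,
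R. A. Wilson, \emph{Atlas of Finite Groups}. Oxford, 1985.

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and
Deligne--Lusztig varieties II. Ann. of Math. 185 (2017).

\bibitem[BK]{BK} J. Brundan, A. Kleshchev, James' regularization theorem for
double covers of symmetric groups. J. Algebra 306 (2006).

\bibitem[BMM]{BMM} M. Brou\'e, G. Malle, J. Michel, Generic blocks of finite
reductive groups. Ast\'erisque 212 (1993).

\bibitem[BP]{BP} M. Brou\'e, L. Puig, A Frobenius theorem for blocks. Invent.
Math. 56 (1980).

\bibitem[Ca]{Ca} R. W. Carter, \emph{Finite Groups of Lie Type}. Wiley, 1985.

\bibitem[CE1]{CE94} M. Cabanes, M. Enguehard, On unipotent blocks and their
ordinary characters. Invent. Math. 117 (1994).

\bibitem[CE2]{CE99} M. Cabanes, M. Enguehard, On blocks of finite reductive
groups and twisted induction. Adv. Math. 145 (1999).

\bibitem[CS]{CS} M. Cabanes, B. Sp\"ath, Equivariance and extendibility in
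finite reductive groups with connected center. Math. Z. 275 (2013).

\bibitem[DGPS]{DGPS} A. D\'{\i}az, A. Glesser, S. Park, R. Stancu, Tate's and
Yoshida's theorems on control of transfer for fusion systems. J. London Math.
Soc. 84 (2011).

\bibitem[DN]{DN} S. Dolfi, G. Navarro, Large orbits of elements centralized by a
Sylow subgroup. Arch. Math. 93 (2009).

\bibitem[En]{En} M. Enguehard, Vers une d\'ecomposition de Jordan des blocs des
groupes r\'eductifs finis. J. Algebra 319 (2008); see also arXiv:1312.0106.

\bibitem[FM]{FM} M. Fayers, L. Morotti, On the irreducible spin representations
of symmetric and alternating groups which remain irreducible in
characteristic~3. arXiv:2208.05207.

\bibitem[Ge]{Ge} M. Geck, On the Kazhdan--Lusztig order on cells and families.
Comment. Math. Helv. 87 (2012).

\bibitem[GH]{GH} M. Geck, G. Hiss, Basic sets of Brauer characters of finite
groups of Lie type. J. Reine Angew. Math. 418 (1991).

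\bibitem[GMN]{GMN} R. M. Guralnick, G. Malle, G. Navarro, Self-normalizing Sylow
subgroups. Proc. Amer. Math. Soc. 132 (2004).

\bibitem[Gr]{Gr} J.-B. Gramain, On a conjecture of G. Malle and G. Navarro on
nilpotent blocks. Electron. J. Combin. 18 (2011).

\bibitem[Hu]{Hu} J. E. Humphreys, Defect groups for finite groups of Lie type.
Math. Z. 119 (1971).

\bibitem[Is]{Is} I. M. Isaacs, \emph{Character Theory of Finite Groups}.
Academic Press, 1976.

\bibitem[JK]{JK} G. James, A. Kerber, \emph{The Representation Theory of the
Symmetric Group}. Addison-Wesley, 1981.

\bibitem[Ke]{Ke} R. Kessar, Blocks and source algebras for the double covers of
the symmetric and alternating groups. J. Algebra 186 (1996).

\bibitem[KL]{KL} R. Kessar, M. Linckelmann, Dade's ordinary conjecture implies
the Alperin--McKay conjecture. arXiv:1802.05367.

\bibitem[KLN]{KLN} R. Kessar, M. Linckelmann, G. Navarro, A characterisation of
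nilpotent blocks. Proc. Amer. Math. Soc. 143 (2015); arXiv:1402.5871.

\bibitem[KM1]{KM} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height
zero conjecture. Ann. of Math. 178 (2013).

\bibitem[KM2]{KM2} R. Kessar, G. Malle, Jordan correspondence and block
distribution of characters. arXiv:2311.13510.

\bibitem[KP]{KP} B. K\"ulshammer, L. Puig, Extensions of nilpotent blocks.
Invent. Math. 102 (1990).

\bibitem[KT]{KT} A. Kleshchev, P. H. Tiep, On restrictions of modular spin
representations of symmetric and alternating groups. Trans. Amer. Math. Soc.
356 (2004).

\bibitem[Ma]{Ma} G. Malle, Die unipotenten Charaktere von $\tw2F_4(q^2)$. Comm.
Algebra 18 (1990).

\bibitem[MN]{MN} G. Malle, G. Navarro, Blocks with equal height zero degrees.
Trans. Amer. Math. Soc. 363 (2011). Numbering as in arXiv:0909.4190.

\bibitem[MS]{MS} G. Malle, B. Sp\"ath, Characters of odd degree. Ann. of Math.
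184 (2016).

\bibitem[Na]{Na} G. Navarro, \emph{Characters and Blocks of Finite Groups}.
Cambridge, 1998.

\bibitem[Ol]{Ol} J. B. Olsson, \emph{Combinatorics and Representations of Finite
Groups}. Essen, 1993.

\bibitem[OT]{OT} T. Okuyama, Y. Tsushima, Local properties of $p$-block algebras
of finite groups. Osaka J. Math. 20 (1983).

\bibitem[Pa]{Pa} H. Pahlings, Normal $p$-complements and irreducible characters.
Math. Z. 154 (1977).

\bibitem[Ro]{Ro} G. R. Robinson, On the focal defect group of a block,
characters of height zero, and lower defect group multiplicities. J. Algebra
320 (2008).

\end{thebibliography}

\end{document}
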